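\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\ct}{\chi_{\rm top}}
\newcommand{\mero}{\dashrightarrow}
\renewcommand{\tilde}{\widetilde}
\numberwithin{equation}{section}

\begin{document}
\title[Fibrations and families of curves]{Fibrations and families of curves on threefolds with vanishing second Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a compact connected complex threefold with $b_2(Z)=0$. We prove that if the Euler characteristic of $Z$ is not zero, then no compact family of curves covers $Z$, and $Z$ has no dominant meromorphic mapping onto a surface. Honda and Viaclovsky excluded holomorphic mappings when also $b_1(Z)=0$. We determine the structure of $Z$ whenever such a family or mapping exists: it is a principal elliptic Seifert bundle over a projective surface, or a non-isotrivial elliptic fibration over a non-K\"ahler elliptic surface. Both cases occur. For K\"ahler bases we obtain a structure theorem in every dimension.
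\end{abstract}
\maketitle

\section{Introduction}

Our main result is an obstruction to covering a threefold with $b_2=0$ by curves.

\begin{theorem}\label{t:main}
Let $Z$ be a compact connected complex threefold with $b_2(Z)=0$ and $\ct(Z)\ne0$. Then $Z$ is not covered by a compact family of curves, and there is no dominant meromorphic mapping from $Z$ onto a compact complex space of dimension $2$.
\end{theorem}

Here a \emph{compact family of curves} is a compact irreducible analytic subset of the space of $1$-cycles whose general member is reduced and irreducible. The theorem follows from a description of the threefolds that do carry such a family. We write $a(Z)$ for the algebraic dimension.

\begin{theorem}\label{t:class}
Let $Z$ be a compact connected complex threefold with $b_2(Z)=0$. If a compact family of curves covers $Z$, then $Z$ has a dominant meromorphic mapping onto a surface. Every such mapping is the composition of a holomorphic elliptic fibration $f:Z\to W$, all of whose fibers are curves, with a generically finite meromorphic mapping. Exactly one of the following holds.
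\begin{itemize}
\item[(I)] $a(Z)=2$. An elliptic curve $E$ acts holomorphically on $Z$ with finite stabilizers, and $f$ is the quotient mapping. The surface $W$ is projective with quotient singularities, $b_1(W)=0$, and $b_2(W)=2-b_1(Z)\in\{1,2\}$.
\item[(II)] $a(Z)=1$ and $b_1(Z)=1$. The surface $W$ is a smooth non-K\"ahler elliptic surface with $b_1(W)=1$ and $b_2(W)=0$, and the $j$-invariant of $f$ is not constant.
\end{itemize}
In both cases $\ct(Z)=0$, and both cases occur.
\end{theorem}

\begin{corollary}
Let $Z$ be as in Theorem~\ref{t:class}. If $a(Z)=0$, then no compact family of curves covers $Z$, whatever $\ct(Z)$ is. If $b_1(Z)=0$ and such a family exists, then $Z$ is of type {\rm (I)}.
\end{corollary}

Calabi--Eckmann threefolds over $\PP^1\times\PP^1$ and elliptic Hopf threefolds over $\PP^2$ are of type (I). We construct threefolds of type (II) over Hopf surfaces. Type (I) has an analogue in every dimension. Recall that a space is in Fujiki's class $\mathcal C$ if it is bimeromorphic to a compact K\"ahler manifold.

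\begin{theorem}\label{t:high}
Let $Z$ be a compact connected complex manifold of dimension $n\ge3$ with $b_2(Z)=0$. Suppose that $Z$ has a dominant meromorphic mapping onto a space of dimension $n-1$ in class $\mathcal C$; this holds for instance if $a(Z)=n-1$. Then an elliptic curve $E$ acts holomorphically on $Z$ with finite stabilizers, and the mapping factors through $Z/E$. The quotient is Moishezon with $b_2(Z/E)\le2$, and $\ct(Z)=0$.
\end{theorem}

\begin{remark}
Honda and Viaclovsky \cite{HV} proved that a threefold with $b_1=b_2=0$ and $\ct\neq0$ has no surjective holomorphic mapping onto a surface. Building on this, Peternell \cite{Pet} excluded compact covering families of curves, and hence meromorphic mappings onto surfaces, for complex structures of algebraic dimension zero on $S^6$. The vanishing of $\ct(Z)$ for threefolds with $b_2(Z)=0$ and $a(Z)=2$ is due to Campana, Demailly and Peternell \cite[Theorem~2.1]{CDP}; see also \cite{LRS}. Our proof does not use these results. The argument of \cite{HV} shows that the base is Moishezon when $b_1(Z)=0$. Type (II) shows that this fails for $b_1(Z)>0$, and most of our work concerns that case.
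\end{remark}

\begin{remark}
The hypotheses of Theorem~\ref{t:main} are sharp. The blowup of a Calabi--Eckmann threefold at a point has $b_2=1$ and $\ct=2$, and maps onto $\PP^1\times\PP^1$. Mappings onto curves cannot be excluded, since $S^6$ has complex structures which fiber over $\PP^1$ \cite{AC,En,Vi}. We do not treat non-compact families of curves, nor bases outside class $\mathcal C$ when $n\ge4$.
\end{remark}

\subsection{Outline of the paper}
In Section~\ref{s:pre} we show that the general fiber is elliptic, and that the monodromy is either trivial or has no invariant vector. Section~\ref{s:triv} treats trivial monodromy and proves Theorem~\ref{t:high}. For non-trivial monodromy, we identify the base in Section~\ref{s:base}, prove a local triviality statement in Section~\ref{s:local}, and arrive at type (II) in Section~\ref{s:nontriv}. Section~\ref{s:fam} passes from compact families to mappings. The examples are in Section~\ref{s:ex}.

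\section{Preliminaries}\label{s:pre}

Cohomology has real coefficients, and a divisor is \emph{null-homologous} if its class in $H^2$ vanishes. For a proper surjection $g:X\to Y$ with connected fibers, the Leray spectral sequence gives the exact sequence
\begin{equation}\label{e:five}
0\to H^1(Y)\to H^1(X)\to H^0(Y,R^1g_*\RR)\to H^2(Y)\to H^2(X).
\end{equation}
As in \cite{HV}, we use it to bound the cohomology of the base.

Our reference for surfaces is \cite{BHPV}. We use \emph{Zariski's lemma} in this form: on a smooth fibered surface, a divisor supported in a fiber, and of degree zero on every component of that fiber, is a rational multiple of the fiber. We also use the following results of Kodaira on a relatively minimal elliptic surface over a disc. The monodromy determines the type of the central fiber up to its multiplicity $m$. If $m>1$, the type is $mI_b$. The monodromy is trivial exactly for the types $mI_0$. A generator of the direct image of the canonical sheaf vanishes to order $m-1$ along each component of the central fiber, and nowhere else.

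\subsection{A model of the mapping}\label{ss:model}
Let $Z$ be a compact connected complex manifold of dimension $n\ge3$ with $b_2(Z)=0$. Let $Z\mero Y_0$ be a dominant meromorphic mapping onto a reduced irreducible compact space of dimension $n-1$. We assume that $n=3$ or that $Y_0$ is in class $\mathcal C$.

By Stein factorization, flattening \cite{Hi} and resolution of singularities, the mapping factors through a manifold $Y$ which is generically finite over $Y_0$ and has the following property. If $X$ is the normalized graph of $Z\mero Y$, with projections
\[
p:X\to Z,\qquad g:X\to Y,
\]
then all fibers of $g$ are connected curves. If $Y_0$ is in class $\mathcal C$, we take $Y$ to be K\"ahler.

Choose a resolution $Z'\to X$ such that $\phi:Z'\to Z$ is a composition of blowups with smooth centers. Let $f':Z'\to Y$ be the induced mapping, and let $E_i$ be the exceptional prime divisors of $\phi$. Their classes span $H^2(Z')$, and
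\begin{equation}\label{e:can}
K_{Z'}=\phi^*K_Z+\sum a_iE_i,\qquad a_i>0.
\end{equation}

\begin{lemma}\label{l:ell}
No $E_i$ dominates $Y$, and the general fiber of $f'$ is an elliptic curve.
\end{lemma}
\begin{proof}
Suppose that $E_i$ dominates $Y$. If $n=3$, then $E_i$ is Moishezon, so $Y$ is projective. Thus $Y$ is K\"ahler in every case. Since $E_i$ is ample on the general fiber, $Z'$ is bimeromorphic to a space which is projective over $Y$. Hence $Z$ is in class $\mathcal C$, which is impossible when $b_2(Z)=0$. Now \eqref{e:can} shows that $K_{Z'}$ has degree zero on the general fiber.
\end{proof}

\subsection{Monodromy}
Let $U\subset Y$ be a dense Zariski open set which misses all $f'(E_i)$ and over which $f'$ is a submersion. Then $Z_U:=f'^{-1}(U)$ is also a Zariski open subset of $Z$. Put $\cV=R^1f'_*\RR|_U$.

\begin{lemma}\label{l:mono}
Either $H^0(U,\cV)=0$, or $\cV$ is trivial and $Z_U\to U$ is a principal bundle under a fixed elliptic curve $E$.
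\end{lemma}
\begin{proof}
If $H^0(U,\cV)\ne0$, the monodromy fixes a primitive integral vector. In a suitable basis it then acts on the period $\tau$ by integer translations. So $e^{2\pi i\tau}$ is a bounded holomorphic function on $U$. It extends to $Y$ and is constant. Hence $\tau$ is constant and the translations are zero.
\end{proof}

\subsection{Topological constraints}
Let $N\subset H^2(Y)$ be the span of the classes of divisors.

\begin{lemma}\label{l:bound}
We have $\dim H^2(Y)/N\le\dim H^0(U,\cV)\le2$.
\end{lemma}
\begin{proof}
The kernel of $H^2(Y)\to H^2(U)$ is contained in $N$. The restriction $H^2(Z')\to H^2(Z_U)$ is zero, because the $E_i$ miss $Z_U$. So the image of $H^2(Y)$ in $H^2(U)$ lies in the kernel of $H^2(U)\to H^2(Z_U)$. By \eqref{e:five}, this kernel is a quotient of $H^0(U,\cV)$.
\end{proof}

\begin{lemma}\label{l:inj}
Let $h:M\to B$ be a proper holomorphic mapping from a normal space onto a manifold, all of whose fibers are connected curves. Suppose that $H^0(B^\circ,R^1h_*\RR)=0$ for some dense Zariski open $B^\circ\subset B$. Then $h^*:H^2(B)\to H^2(M)$ is injective.
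\end{lemma}
\begin{proof}
By \eqref{e:five}, it suffices to show that a global section of $R^1h_*\RR$ vanishes. Represent its germ at $b\in B$ by $\alpha\in H^1(h^{-1}(D))$, with $D$ a ball, and put $D^\circ=D\cap B^\circ$. The section vanishes over $D^\circ$, so $\alpha=h^*\beta$ on $h^{-1}(D^\circ)$ for some $\beta\in H^1(D^\circ)$.

Take a hypersurface germ $T\subset M$ which meets $h^{-1}(b)$ in one point. After shrinking $D$, the mapping $T\to D$ is finite and surjective, and $\alpha|_T=0$. By transfer, $\beta=0$. On a normal space, restriction to a dense Zariski open set is injective on $H^1$. Hence $\alpha=0$.
\end{proof}

\section{The case of trivial monodromy}\label{s:triv}

We first show that a K\"ahler base always leads to this case. Restricting the fibration to curves in the base is a device also used for locally conformally K\"ahler manifolds in \cite{APV,OVV}.

\begin{proposition}\label{p:kah}
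If $Y$ is K\"ahler, then $Y$ is projective and $\cV$ is trivial.
\end{proposition}
\begin{proof}
Suppose that $Y$ is not projective. By the Kodaira embedding theorem, $H^{2,0}(Y)\neq0$ and $N$ is a proper subspace of $H^{1,1}(Y,\RR)$. Then $\dim H^2(Y)/N\ge3$, contradicting Lemma~\ref{l:bound}.

Let $A\subset Y$ be a general very ample divisor, and put $G=\phi^*\phi_*f'^*A$. This divisor is effective and null-homologous. It contains $f'^{-1}(A\cap U)$ and does not dominate $Y$. Let $C\subset Y$ be a general complete intersection curve. Then $S=f'^{-1}(C)$ is a smooth connected surface, and $G|_S$ is a non-zero effective null-homologous divisor supported in fibers.

By Zariski's lemma, $G|_S$ is a positive combination of fibers. So $H^2(C)\to H^2(S)$ is zero, and Lemma~\ref{l:inj} gives $H^0(C\cap U,\cV)\ne0$. By the Lefschetz theorem, $\pi_1(C\cap U)\to\pi_1(U)$ is surjective. Hence $H^0(U,\cV)\ne0$, and Lemma~\ref{l:mono} applies.
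\end{proof}

\begin{proposition}\label{p:act}
If $\cV$ is trivial, then the action of $E$ on $Z_U$ extends to a holomorphic action on $Z$ with finite stabilizers.
\end{proposition}
\begin{proof}
Let $v$ be the vector field on $Z_U$ which generates the action. To extend $v$ to $Z$, it suffices to extend it near a general point of each prime divisor $D\subset Z\setminus Z_U$. Since the fibers of $g$ are curves, the strict transform $D'\subset Z'$ maps onto a divisor $\Gamma\subset Y\setminus U$. Near a general point of $\Gamma$, take coordinates $(z,t)\in\Delta^{n-2}\times\Delta$ with $Y\setminus U=\{t=0\}$.

For almost all $z$ the surface $S_z=f'^{-1}(\{z\}\times\Delta)$ is smooth. Its monodromy is trivial, so its relatively minimal model has central fiber $mI_0$, and $v$ is holomorphic on that model. The central fiber of $S_z$ consists of an elliptic curve $C_0$ and the exceptional curves $R_j$ of the mapping to the model.

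On the components of this fiber, $K_{S_z}$ has the same degrees as a divisor $\sum b_jR_j$ with all $b_j>0$. By \eqref{e:can}, it also has the same degrees as $\sum a_iE_i|_{S_z}$. Zariski's lemma gives
\[
\sum a_iE_i|_{S_z}=\sum b_jR_j+c\,\operatorname{div}(t),\qquad c\in\QQ.
\]
The coefficient of $C_0$ shows that $c\ge0$. Therefore every $R_j$ lies in $\bigcup E_i$.

Near a general point of $D'$, take a chart $(z,s,u)$ which misses $\bigcup E_i$ and in which $f'^{-1}(\Gamma)=D'=\{s=0\}$. The chart misses all $R_j$, so $v|_{S_z}$ is holomorphic in it for almost all $z$. The coefficients of negative powers of $s$ in the Laurent expansion of $v$ thus vanish for almost all $z$, and hence identically. So $v$ extends to $Z$.

The flow of $v$ factors through $E$, since it does so on $Z_U$. At a fixed point, $E$ would act holomorphically and linearly on each space of jets. These actions are trivial because $E$ is compact and connected, so $E$ would act trivially on $Z$. Hence there are no fixed points, and all stabilizers are finite.
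\end{proof}

In this situation $v$ has no zeros, so $\ct(Z)=0$. By the slice theorem, $W=Z/E$ is a normal space with quotient singularities. It is bimeromorphic to $Y$. The Leray spectral sequence of $Z\to W$ has
\begin{equation}\label{e:gysin}
E_2^{p,q}=H^p(W)\otimes H^q(E).
\end{equation}
Since $H^2(Z)=0$, the differential $H^1(E)\to H^2(W)$ is surjective, so $b_2(W)\le2$. Together with Proposition~\ref{p:kah}, this proves Theorem~\ref{t:high}.

\begin{proposition}\label{p:I}
If $n=3$ and $\cV$ is trivial, then $Z\to W$ is of type {\rm (I)}, and every irreducible curve in $Z$ is an orbit.
\end{proposition}
\begin{proof}
Since $H^2(Z)=0$, the differential $H^1(W)\otimes H^1(E)\to H^3(W)$ is injective. Poincar\'e duality on the orbifold $W$ gives $2b_1(W)\le b_3(W)=b_1(W)$, so $b_1(W)=0$. The singularities of $W$ are rational, so $b_1(Y)=0$ and $Y$ is K\"ahler. By Proposition~\ref{p:kah}, $Y$ is projective. Then so is $W$, as a contraction of a projective surface with rational singularities \cite{Ar}.

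Thus $b_2(W)\ge1$, and \eqref{e:gysin} gives $b_1(Z)=2-b_2(W)$. As $Z$ is not Moishezon, $a(Z)=2$. Finally, the pullback of an ample divisor on $W$ is null-homologous, so every irreducible curve in $Z$ maps to a point.
\end{proof}

\section{Constraints on the base}\label{s:base}

In this section and in Section~\ref{s:nontriv}, we assume that $n=3$ and $H^0(U,\cV)=0$. By Proposition~\ref{p:kah}, $Y$ is not K\"ahler. By Lemma~\ref{l:bound}, $H^2(Y)$ is spanned by curves. Divisors on a non-projective surface have non-positive square, so the intersection form of $Y$ is negative definite. In particular $p_g(Y)=0$, and a divisor of square zero is null-homologous. Let $\epsilon:Y\to W$ be the minimal model.

\begin{lemma}\label{l:theta}
For each prime divisor $D\subset Z$, there is a non-zero effective null-homologous $\QQ$-divisor $\Theta_D$ on $Y$ with $p^*D=g^*\Theta_D$.
\end{lemma}
\begin{proof}
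The divisor $\phi^*D$ has degree zero on all curves, so it does not dominate $Y$. Let $\Gamma\subset Y$ be an irreducible curve, and apply Zariski's lemma over a general disc transverse to $\Gamma$. We find that $\phi^*D$ is a rational multiple of $f'^*\Gamma$ over the general point of $\Gamma$. No divisor of $X$ maps to a point of $Y$, so $p^*D=g^*\Theta_D$ for an effective $\Theta_D\ne0$. Its class vanishes by Lemma~\ref{l:inj}.
\end{proof}

Suppose for the moment that $a(Y)=0$. Then $Y$ and $W$ contain finitely many curves. We call a connected component of the union of all curves a \emph{maximal curve}.

\begin{lemma}\label{l:max}
If $a(Y)=0$, then each maximal curve of $W$ either is the support of an effective null-homologous divisor, or has $b_1=0$.
\end{lemma}
\begin{proof}
The inverse image of a maximal curve of $W$ is a maximal curve $K\subset Y$ with the same first Betti number. It suffices to prove the statement for $K$.

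Suppose first that the classes of the components of $K$ are linearly dependent. Write a relation as $\Theta_+-\Theta_-$, with $\Theta_\pm$ effective and without common components, and $\Theta_+\ne0$. Then $\Theta_+^2=\Theta_+\cdot\Theta_-\ge0$, so $\Theta_+$ is null-homologous. Its support contains every irreducible curve that meets it, and therefore equals $K$.

Otherwise the intersection matrix of $K$ is negative definite. By Grauert's criterion, $K$ contracts to a point $y$ of a normal surface $Y^\flat$. Put $C=p(g^{-1}(K))$. If $C$ contained a prime divisor $D$, then the part of $\Theta_D$ supported in $K$ would be non-zero and of square zero. So $C$ is a curve.

For $z\in C$, the set $g(p^{-1}(z))$ is a point or a connected curve, and it meets $K$. Hence it lies in $K$. By Zariski's main theorem, $Z\mero Y^\flat$ is holomorphic near $C$, and its fiber over $y$ is $C$. A smooth surface germ transverse to $C$ at a general point is therefore finite over $(Y^\flat,y)$. By transfer, the link of $y$ has $b_1=0$. This implies $b_1(K)=0$ \cite[Section~2.3]{Di}.
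\end{proof}

We need the following result on class VII surfaces. The bound is due to Kato, and the case of equality follows from the existence of a global spherical shell, proved by Dloussky, Oeljeklaus and Toma.

\begin{theorem}[\cite{Na,DOT}]\label{t:DOT}
A minimal surface of class {\rm VII} with $b_2>0$ contains at most $b_2$ rational curves. If it contains exactly $b_2$, then it contains a cycle of rational curves.
\end{theorem}

\begin{proposition}\label{p:W}
We have $b_1(W)=1$ and $b_2(W)=0$. The irreducible curves in $W$ are smooth, elliptic and pairwise disjoint.
\end{proposition}
\begin{proof}
Suppose that $a(W)=1$. Then $W$ is elliptic, $K_W^2=0$, and all curves lie in fibers. Since $b_1(W)=2q-1$, Noether's formula gives $0\le\ct(W)=12(1-q)\le0$. So $b_1(W)=1$, $b_2(W)=0$, and every fiber is a multiple of a smooth elliptic curve.

Suppose that $a(W)=0$. Then $W$ is of class VII and $b_1(W)=1$. Every irreducible curve $C\subset W$ has $K_W\cdot C\ge0$, by adjunction, minimality and negative definiteness. Let $K$ be a maximal curve. If $b_1(K)=0$, its components are rational. If $K$ is the support of an effective null-homologous divisor, then each component has $K_W\cdot C=0$, and so $C^2=2p_a(C)-2$. By Lemma~\ref{l:max}, every non-rational curve therefore has $C^2=0$. Such a curve is null-homologous and meets no other curve.

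It follows that $H^2(W)$ is spanned by rational curves. If $b_2(W)>0$, then by Theorem~\ref{t:DOT} the rational curves form a basis, and some of them form a cycle. The maximal curve containing this cycle has $b_1\ne0$ and only rational components. Lemma~\ref{l:max} then gives a linear relation among the basis, a contradiction.

So $b_2(W)=0$. All irreducible curves then have arithmetic genus one and are pairwise disjoint. If there is a curve, $W$ is a Hopf surface by a theorem of Kodaira \cite[V.18]{BHPV}, and so it has no rational curve.
\end{proof}

\begin{proposition}\label{p:flat}
The mapping $f:Z\mero W$ is holomorphic, and its fibers are connected curves.
\end{proposition}
\begin{proof}
The fibers of $\phi$ are connected by chains of rational curves, and $W$ has no rational curve. So $\epsilon\circ f'$ descends to $Z$, with connected fibers. If $f$ mapped a prime divisor $D$ to a point $w$, then $\Theta_D$ would be supported in $\epsilon^{-1}(w)$. A non-zero $\epsilon$-exceptional divisor is never null-homologous.
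\end{proof}

\section{Elliptic fibrations over a bidisc}\label{s:local}

The next proposition shows that the singular fibers do not change along the discriminant. Nakayama \cite{Nk} studied the bimeromorphic structure of such fibrations. We need a biholomorphic statement, which we prove directly.

\begin{proposition}\label{p:lift}
Let $f:M\to\Delta^2$ be a proper holomorphic mapping from a smooth threefold onto a bidisc with coordinates $(z,t)$. Suppose that all fibers are connected curves, that $f$ is a submersion with elliptic fibers over $\{t\ne0\}$, and that $K_M$ has degree zero on every curve in a fiber. Then the following hold near the origin.
\begin{itemize}
\item[(i)] The $j$-invariant is meromorphic.
\item[(ii)] If $j$ does not depend on $z$, then $\partial/\partial z$ lifts to a holomorphic vector field on $M$.
\end{itemize}
\end{proposition}
\begin{proof}
We shrink $\Delta^2$ freely. The fibers have codimension $2$, so $f_*K_M$ is reflexive of rank one, hence invertible. Let $\Psi$ be a generator. Over $\{t\neq0\}$ write $\Psi=dz\wedge dt\wedge\eta$, where $\eta$ is a nowhere vanishing $1$-form on the fibers. Let $g_2,g_3$ be the Weierstrass invariants of the period lattice of $\eta$.

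\emph{Step 1: Weierstrass coordinates.}
Choose a smooth surface germ $T\subset M$ which is finite over $\Delta^2$, of degree $d$. Let $M_T$ be a resolution of the closure of the part of $M\times_{\Delta^2}T$ over $\{t\ne0\}$. The diagonal gives a meromorphic section $\sigma$ of $M_T\to T$. On the smooth fibers put $x=\wp(\int_\sigma\eta)$ and $y=\wp'(\int_\sigma\eta)$. We check that $x,y,g_2,g_3$ are meromorphic on $M_T$.

The direct image of $\cO(2\sigma)$ is coherent. So there is a meromorphic function $x_0$ on $M_T$ of the form $ax+b$, where $a\ne0$ and $b$ are functions on a dense open subset of $T$. The vertical vector field $v$ with $\eta(v)=1$ is meromorphic, and
\[
(vx_0)^2=4a^{-1}(x_0-b)^3-ag_2(x_0-b)-a^2g_3.
\]
The derivation $(vx_0)^{-1}v$ acts on the right side as $d/dx_0$. Applying it three, two, one and zero times shows in turn that $a,b,g_2,g_3$ are meromorphic. Hence so are $x$ and $y=vx$. This proves (i).

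\emph{Step 2: Normalization of $\Psi$.}
The discriminant $\delta=g_2^3-27g_3^2$ is meromorphic, with no zeros or poles off $\{t=0\}$. After multiplying $\Psi$ by a unit, we may assume $\delta=t^k$. If $j$ does not depend on $z$, then neither do $g_2$ and $g_3$. Let $J\to\Delta$ be the relatively minimal elliptic surface given by
\[
y^2=4x^3-g_2(t)x-g_3(t),
\]
and put $\omega=dt\wedge dx/y$. Put $S_z=f^{-1}(\{z\}\times\Delta)$. This surface is smooth for almost all $z$, and it is then relatively minimal by the hypothesis on $K_M$.

A holomorphic form of top degree extends across a divisor exactly when it is locally square integrable. Let $A(t)$ be the covolume of the period lattice. Consider $t^i\Psi$ on $M$, $t^i\omega$ on $J$, and $t^i\,dt\wedge\eta$ on a smooth $S_z$. By Fubini's theorem, each of these is holomorphic exactly when $|t|^{2i}A(t)$ is integrable near $0$. For $\Psi$, this means $i\ge0$. Hence $\omega$ and $dt\wedge\eta$ generate the direct images of $K_J$ and $K_{S_z}$.

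\emph{Step 3: The vector field.}
Let $h=(t,x,y):M_T\mero J$. The form $h^*\omega$ is holomorphic, and so is its trace under the generically finite mapping $M_T\to M$. Let $\Omega$ be this trace divided by $d$. Since $dx/y$ restricts to $\eta$ on the fibers,
\[
dt\wedge\Omega=0,\qquad dz\wedge\Omega=\Psi.
\]
Define a meromorphic vector field $\xi$ on $M$ by $\iota_\xi\Psi=\Omega$. Then $\xi(t)=0$ and $\xi(z)=1$. It remains to show that $\Omega$ vanishes on the divisor of $\Psi$.

Every component of $f^{-1}\{t=0\}$ dominates $\{t=0\}$, so orders of vanishing can be computed on a general $S_z$. Let $m$ be the multiplicity of its central fiber. If $m=1$, then $\Psi$ has no zeros by Step~2, and we are done.

If $m>1$, the fiber is of type $mI_b$. Along each component, $t$ vanishes to order $m$ and $\Psi$ to order $m-1$. The central fiber of $J$ is then of type $I_b$, which is reduced with normal crossings. So $\omega/t$ has logarithmic poles. This property is preserved by pullback and by trace, so $\Omega/t$ has at most a simple pole along each component. Thus $\Omega$ vanishes to order at least $m-1$, and $\xi$ is holomorphic.
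\end{proof}

\section{The case of non-trivial monodromy}\label{s:nontriv}

We return to the fibration $f:Z\to W$ of Proposition~\ref{p:flat}.

\begin{proposition}\label{p:euler}
There is a finite, possibly empty, union $\Sigma\subset W$ of disjoint smooth elliptic curves such that $f$ is a submersion outside $\Sigma$. Near each point of $\Sigma=\{t=0\}$, the fibration $f$ is the product of a disc with an elliptic surface over the $t$-disc. Consequently $\ct(Z)=0$.
\end{proposition}
\begin{proof}
By Proposition~\ref{p:W}, the discriminant locus consists of finitely many points and disjoint smooth elliptic curves. So $j$ is meromorphic on $W$, by Proposition~\ref{p:lift}(i).

If $a(W)=1$, let $\Sigma$ be the union of those fibers of the elliptic fibration of $W$ which meet the discriminant locus. Near a point of $\Sigma$, choose coordinates in which that fibration is given by a power of $t$. Then $j$ depends only on $t$.

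If $a(W)=0$, then $j$ is constant. At an isolated point of the discriminant locus, both coordinate vector fields would lift by Proposition~\ref{p:lift}(ii), and $f$ would be a submersion. So there is no such point, and we let $\Sigma$ be the discriminant locus.

In both cases, the flow of the lift of $\partial/\partial z$ gives the local product structure. Thus $f^{-1}(\Sigma)$ is a topological fiber bundle over a union of tori, and its complement is a torus bundle. By additivity, $\ct(Z)=0$.
\end{proof}

\begin{proposition}\label{p:j}
The $j$-invariant of $f$ is not constant.
\end{proposition}
\begin{proof}
Suppose that all fibers over $W^\circ=W\setminus\Sigma$ are isomorphic to $E$. The monodromy group is then a non-trivial cyclic group $G\subset\operatorname{Aut}(E,0)$. Let $\tilde W\to W$ be the associated $G$-cover, branched along part of $\Sigma$. It is smooth. The fixed locus of each element of $G$ is $\tilde W$ or a union of elliptic curves, and has Euler characteristic zero. Over the inverse image $\tilde W^\circ$ of $W^\circ$, the pullback of $f$ is a principal $E$-bundle $P$.

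We first compactify $P$. By Proposition~\ref{p:euler}, near a point over $\Sigma$ it extends to the product of a disc with a relatively minimal elliptic surface with central fiber $mI_0$. The transition mappings between these extensions are bimeromorphic. They are holomorphic because the fibers contain no rational curves. We obtain a compact manifold $\tilde Z\supset P$ with compatible actions of $G$ and $E$. The stabilizers in $E$ are finite, and $\tilde Z/E=\tilde W$.

The $G$-covering $P\to f^{-1}(W^\circ)$ extends to a meromorphic mapping $\tilde Z\mero Z$. Pushing forward to $H^2(Z)=0$, we see that
\begin{equation}\label{e:van}
\text{every class in }H^2(\tilde Z)^G\text{ restricts to zero on }P.
\end{equation}

The Leray spectral sequence of $\tilde Z\to\tilde W$ has the form \eqref{e:gysin} and is $G$-equivariant. Put $L^p=(H^p(\tilde W)\otimes H^1(E))^G$. Then $L^0=L^4=0$, and $\dim L^1=\dim L^3$ by duality. The Lefschetz numbers of all elements of $G$ vanish, so $\sum(-1)^p\dim L^p=0$. Hence $\dim L^2=2\dim L^1$. Moreover $\dim L^1$ is even, since $G$ commutes with the complex structure of $H^1(E)$.

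If $L^1\ne0$, then $d_2:L^1\to H^3(\tilde W)^G=H^3(W)\simeq\RR$ has a non-zero kernel. An element of the kernel gives a class in $H^2(\tilde Z)^G$. This class is non-zero on $P$, because $H^1(\tilde W)\to H^1(\tilde W^\circ)$ is injective and no differential ends in $E_2^{1,1}$. This contradicts \eqref{e:van}, so $L^1=L^2=0$.

Now $d_2:H^1(E)\to H^2(\tilde W)$ is an element of $\operatorname{Hom}_G(H^1(E),H^2(\tilde W))\simeq L^2=0$. So a basis of $H^1(E)$ extends to $\tilde Z$. The cup product of the two extensions has non-zero integral over a fiber, and so does its average over $G$. This again contradicts \eqref{e:van}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:class} for mappings]
Given a dominant meromorphic mapping onto a surface, form the model of Subsection~\ref{ss:model}. If $\cV$ is trivial, we are in case (I) by Proposition~\ref{p:I}.

Otherwise $H^0(U,\cV)=0$, by Lemma~\ref{l:mono}, and we have $f:Z\to W$ as above. By Proposition~\ref{p:j}, $a(W)=1$, so $W$ is elliptic. Since $b_1(Z)\ge b_1(W)=1$ and $0=\ct(Z)=2-2b_1(Z)-b_3(Z)$, we get $b_1(Z)=1$. The function $j$ has a pole, so $Z$ contains a rational curve. If $a(Z)$ were $2$, then Propositions~\ref{p:kah} and~\ref{p:I}, applied to the algebraic reduction, would show that all curves in $Z$ are elliptic. Hence $a(Z)=1$, and we are in case (II).
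\end{proof}

\section{Compact families of curves}\label{s:fam}

The following proposition completes the proof of Theorem~\ref{t:main}. Its first step is Peternell's argument for $S^6$ \cite[Theorem~2.1]{Pet}.

\begin{proposition}\label{p:fam}
Let $Z$ be a compact connected complex threefold with $b_2(Z)=0$. If a compact family of curves covers $Z$, then $Z$ has a dominant meromorphic mapping onto a surface.
\end{proposition}
\begin{proof}
Let $T$ be a compact covering family of minimal dimension. If a general point lies on exactly one member, then $\dim T=2$ and we obtain $Z\mero T$. We may therefore assume that a general point $z$ lies on two distinct irreducible members $C_0$ and $C_1$.

\emph{Step 1: Reduction to $a(Z)=1$.}
If $\dim T\ge3$, a component of the family of members through $z$ has positive dimension smaller than $\dim T$. By minimality it sweeps out a surface, which contains $z$. If $\dim T=2$, the members meeting $C_0$ include a compact one-dimensional family through $C_1$, which again sweeps out a surface containing $z$. So $Z$ has infinitely many prime divisors, and $a(Z)\ge1$ by \cite{Kr}. If $a(Z)=2$, the algebraic reduction is the required mapping. We assume from now on that $a(Z)=1$, with algebraic reduction $q:Z\mero Q$.

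\emph{Step 2: The fibers of $q$.}
The fibers are null-homologous divisors, so a general member of $T$ lies in a fiber. A resolution of a general fiber $F$ thus has two irreducible curves through a general point, which forces it to be projective. If $q$ had a point of indeterminacy, another fiber would cut out a non-zero effective null-homologous divisor on this projective surface. Hence $q$ is holomorphic and $F$ is smooth. Since $H^2(Z)=H^4(Z)=0$, we have $c_1(F)=c_2(F)=0$. So $F$ is abelian or bielliptic.

After modifying $T$, we may assume that it is smooth and that the induced mapping $r:T\to Q$ is holomorphic. The connected components of a general fiber of $r$ give nef classes $\theta_1,\dots,\theta_l\in H^2(F)$. Their sum $\theta$ is invariant under monodromy. It has positive square because $C_0$ meets $C_1$, so it is ample.

Let $c\in Q$ be any point. Through a point of each connected component of $r^{-1}(c)$, choose a general germ of a curve which is finite over a small disc $\Delta\ni c$. The corresponding members sweep out a divisor in $q^{-1}(\Delta)$. On the fibers over $\Delta\setminus\{c\}$ its class is a combination of the $\theta_i$ with positive coefficients, hence ample. So $q^{-1}(\Delta)$ is bimeromorphic to a space projective over $\Delta$, by a mapping which is an isomorphism over $\Delta\setminus\{c\}$.

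\emph{Step 3: Monodromy.}
Let $Q^\circ\subset Q$ be a dense Zariski open set over which $q$ is smooth with projective fibers. Let $I\subset H^1(F)$ be the space of monodromy invariants. By the theorem of the fixed part \cite{Sch}, $I$ is a Hodge substructure.

Suppose that $F$ is bielliptic, or that $F$ is abelian and $\dim I=2$. The Albanese mapping in the first case, and the quotient defined by $I$ in the second, fiber $F$ by elliptic curves in a monodromy invariant way. These fibrations give a mapping from $q^{-1}(Q^\circ)$ onto a surface $Y^\circ$ which is proper over $Q^\circ$. Near each $c\notin Q^\circ$, take the closure of $Y^\circ$ in the relative Hilbert scheme of the projective model from Step~2. This closure is proper over $\Delta$. We thus compactify $Y^\circ$ and extend the mapping meromorphically to $Z$, as required.

It remains to exclude that $F$ is abelian with $\dim I=0$ or $4$. The local invariant cycle theorem \cite{Cl,Sa} says that, for a manifold projective over a disc, a class on a smooth fiber which is invariant under the local monodromy extends to the manifold. Apply it to a smooth projective model dominating $q^{-1}(\Delta)$, and push forward. It follows that every invariant class in $H^2(F)$ extends to a section of $R^2q_*\RR$ over $Q$. Since $H^2(Z)=0$, the differential
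\[
H^0(Q,R^2q_*\RR)\to H^2(Q,R^1q_*\RR)
\]
is injective. Its target is the space of coinvariants of $H^1(F)$, which is dual to $I$ by the polarization. So the invariants in $H^2(F)$ have dimension at most $\dim I$. This is false for $I=0$ because of $\theta$. It is false for $\dim I=4$ because all of $H^2(F)\simeq\RR^6$ is then invariant.
\end{proof}

\section{Threefolds of type (II)}\label{s:ex}

The construction uses translation by a section of a rational elliptic surface, followed by a logarithmic transformation. These ingredients also appear in the constructions of complex structures on $S^6$ in \cite{En,Vi}.

\begin{proposition}
There is a compact complex threefold with $b_2=0$ which maps holomorphically onto a Hopf surface.
\end{proposition}
\begin{proof}
By \cite{OS}, there is a rational elliptic surface $R\to\PP^1$ whose only reducible fiber is of type $I_8$ and whose Mordell--Weil group is generated by a section $P$ of height $1/8$. The height formula \cite{Sh} shows that $P$ meets the component numbered $3$ or $5$. So the translation $\tau_P$ permutes the eight components transitively.

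Let $O$ be the zero section and $F$ the class of a fiber. Let $P'$ be the projection of $P$ orthogonal to $O$ and to all fiber components. For $n$ divisible by $8$, the section $nP$ has class $O+nP'+\frac{n^2}{16}F$. A $\tau_P$-invariant class has the same degree on all these sections, so it is orthogonal to $P'$ and $F$. By transitivity it is then orthogonal to the eight components. These and $P'$ span $F^\perp$. Hence the invariants in $H^2(R)$ are $\RR F$.

Let $\Lambda=\ZZ+i\ZZ$ act on $\CC\times R$ by $(w,x)\mapsto(w+a+bi,\tau_P^a(x))$, and let $Z_0$ be the quotient. It maps onto $\CC/\Lambda\times\PP^1$. Take a disc $\{|t|<2\}\subset\PP^1$ over which $R$ is smooth. Over it, $\tau_P$ is the translation by a holomorphic function $\alpha(t)$ on the universal covers of the fibers. So $Z_0$ is a family of complex $2$-tori there, and $\gamma=(1,\alpha(t))$ is a period.

For an integer $k\ne0$, remove the fiber over $t=0$ and reglue the family over the disc by the translation by $\frac{k\log t}{2\pi i}\gamma$. The resulting threefold $Z_k$ maps onto a principal $\CC/\Lambda$-bundle over $\PP^1$ with non-zero Chern class. This is a Hopf surface.

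Differentiably $Z_0=M\times S^1$, where $M$ is the mapping torus of $\tau_P$ and $S^1$ has coordinate $\operatorname{Im}w$. Let $M^\circ$ be the complement in $M$ of the part $T^3\times D^2$ lying over $|t|<1$, and let $\mu\in H_1(\partial M^\circ)$ be the meridian. On $|t|=1$ the gluing preserves $\operatorname{Im}w$. So $Z_k=M_k\times S^1$, where $M_k$ is the filling of $M^\circ$ with meridian $\mu+k\gamma$, up to the sign of $k$.

By the Wang sequence, $H^1(M)$ is spanned by $\theta=d\operatorname{Re}w$, and $H^2(M)$ is spanned by the class of a fiber $T^3$. The exact sequence of the pair $(M,M^\circ)$ then shows that $H^1(M^\circ)=\RR\theta$, and that the contraction $\iota_\mu:H^2(M^\circ)\to H^1(\partial M^\circ)$ is injective.

Since $\theta(\mu+k\gamma)=k\ne0$, the exact sequence of $(M_k,M^\circ)$ shows that $H^1(M_k)=0$, and that $H^2(M_k)$ injects into the kernel of $\iota_\mu+k\iota_\gamma$ on $H^2(M^\circ)$. This kernel is zero for all but finitely many $k$. For these $k$, the K\"unneth formula gives $b_2(Z_k)=0$.
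\end{proof}

A Hopf surface is not Moishezon, so this mapping is of type (II). This completes the proof of Theorem~\ref{t:class}.

\end{document}
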